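# Classification of twisted group C\*-algebras of abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the twisted group C\*-algebras of all countable abelian groups, up to isomorphism and up to Morita equivalence. The invariant is ordered K-theory, regarded as a module over the K-theory of the centre. No simplicity, irrationality or finite generation is assumed. In particular, this solves the isomorphism problem for noncommutative tori and solenoids of every dimension. We also exhibit a five-dimensional noncommutative torus that is not isomorphic to its opposite algebra, answering a long-standing question, and we show that five is the least possible dimension.

## 1. Introduction

Let $\Gamma$ be a countable abelian group and $\sigma$ a $\mathbb T$-valued 2-cocycle. The algebra $A=C^*(\Gamma,\sigma)$ is generated by unitaries $u_\gamma$ satisfying
$$u_\gamma u_{\gamma'}=\sigma(\gamma,\gamma')u_{\gamma+\gamma'}=\rho(\gamma,\gamma')u_{\gamma'}u_\gamma .$$
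Here $\rho$ is an alternating bicharacter, with *radical* $R=\{\gamma:\rho(\gamma,\Gamma)=1\}$. These algebras are exactly the separable unital C\*-algebras that carry an ergodic action of a compact abelian group [OPT]. For $\Gamma=\mathbb Z^n$ they are the noncommutative tori, and for $\Gamma=\mathbb Z[1/p]^2$ they are the noncommutative solenoids.

### Previous results

- Irrational rotation algebras were classified by Rieffel [R1] and Pimsner–Voiculescu [PV].
- Latrémolière and Packer [LP] classified noncommutative solenoids up to isomorphism. Carrillo Rouse, Guillaume and Renault [CGR] classified the irrational ones up to Morita equivalence.
- Phillips [P2] proved that simple noncommutative tori are A$\mathbb T$ algebras and classified them. The simple case in general now falls under the classification of simple nuclear C\*-algebras; see [CGSTW].
- For finitely generated $\Gamma$, Elliott and Li [EL] proved that ordered $K_0$ and the centre determine the Morita class.
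- For non-simple algebras, isomorphism results were known for special families, such as the rational tori; see [Th, Ch].

To my knowledge, three problems remained open. The first is the isomorphism problem for non-simple tori. The second is the extension of the Morita classification to all countable abelian groups, raised in [EL]. The third is whether every noncommutative torus is isomorphic to its opposite algebra. This was pointed out by Rieffel (see [P2]) and is called a long-standing open question in [EL]. We settle all three.

### New results

Multiplication $Z(A)\otimes A\to A$ makes $K_*(A)$ a $\mathbb Z/2$-graded module over the ring $K_*(Z(A))$.

**Theorem A.** *Let $A,A'$ be twisted group C\*-algebras of countable abelian groups. They are Morita equivalent if and only if there are an isomorphism $h:Z(A)\to Z(A')$ and a graded group isomorphism $\kappa:K_*(A)\to K_*(A')$ such that*
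$$\kappa(K_0(A)^+)=K_0(A')^+,\qquad \kappa(a\cdot x)=h_*(a)\cdot\kappa(x)$$
*for all $a\in K_*(Z(A))$ and $x\in K_*(A)$. They are isomorphic if and only if there is such a pair with $\kappa[1]=[1]$.*

For torsion-free $\Gamma$ the invariant is explicit. Write $\mathbf e(t)=e^{2\pi it}$. For a finitely generated subgroup $\Gamma_0$, choose a real alternating form $\theta$ on $\Gamma_0$ with $\mathbf e(\theta)=\rho$. Let $\iota_\theta$ be contraction by $\theta$ on the exterior algebra, so that $\iota_\theta(x\wedge y)=\theta(x,y)$. The lattice $\exp(\iota_\theta)\Lambda\Gamma_0$ does not depend on the choice of $\theta$. Put
$$L=\bigcup_{\Gamma_0}\exp(\iota_\theta)\,\Lambda\Gamma_0\ \subset\ \Lambda(\Gamma\otimes\mathbb R),$$
and let $x_0\in\mathbb R$ denote the degree-zero component of $x\in L$.

**Theorem B.** *Let $\Gamma,\Gamma'$ be torsion-free. Then $A$ and $A'$ are Morita equivalent if and only if there are a group isomorphism $g:R\to R'$, a parity-preserving group isomorphism $\kappa:L\to L'$ and a number $\lambda>0$ such that*
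$$\kappa(r\wedge x)=g(r)\wedge\kappa(x),\qquad (\kappa x)_0=\lambda x_0\qquad(r\in R,\ x\in L).$$
*They are isomorphic if and only if one can also arrange $\kappa(1)=1$.*

For $\Gamma=\mathbb Z[1/p]^2$ and an irrational $p$-angle, $R=0$ and the even part of $L$ is the dimension group of [CGR]. Their classification by dimension groups is this case of Theorem B.

Write $A_\theta$ for the noncommutative torus with $\rho=\mathbf e(\theta)$.

**Theorem C.** *Let $\theta$ be the skew-symmetric $5\times5$ matrix whose nonzero entries above the diagonal are*
$$\theta_{12}=\tfrac13,\quad\theta_{13}=\tfrac19,\quad\theta_{23}=\tfrac1{27},\quad\theta_{24}=\tfrac1{81},\quad\theta_{35}=\tfrac1{729},\quad\theta_{45}=\sqrt2 .$$
*Then $A_\theta\not\cong A_\theta^{\rm op}$. Every noncommutative torus of dimension at most four is isomorphic to its opposite.*

The module structure cannot be dropped from Theorem A. For isomorphism this follows from Theorem C. For Morita equivalence, let $B$ be the rotation algebra of angle $\sqrt2$. Then $C(\mathbb T^\infty)\otimes B$ and $C(\mathbb T^\infty)\otimes B\otimes B$ have the same centre and the same $K_1$. Both have $K_0\cong\mathbb Z[\sqrt2]\oplus\mathbb Z^{(\infty)}$, strictly ordered by the first coordinate. But their simple quotients are not Morita equivalent.

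### Method

When $R$ is torsion-free, the proper ideals of $A$ contain no nonzero projections, and the centre may have infinite-dimensional spectrum. The classification theorems for algebras of real rank zero, or with the ideal property, therefore do not cover the non-simple case.

The proof has three parts.

1. Inside an ultrapower, we enlarge each finitely generated part of $A$ to an algebra to which [EL] and [P2] apply.
2. Averaging over the dual group gives a determinant defined on all unitaries. With it we prove a uniqueness theorem for unitaries whose constants do not depend on the centre.
3. We approximate $A\otimes\mathcal K$ by circle algebras over its centre and run an intertwining argument.

The overall scheme is Elliott's [E2]. The use of determinants follows [NT, EGL].

## 2. Structure of the algebras

Put
$$Q=\Gamma/R,\qquad G=\widehat\Gamma,\qquad H=\widehat Q\subset G,\qquad X=\widehat R=G/H .$$
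The class of $\sigma$ is determined by $\rho$, and we may take $\sigma$ to be pulled back from $Q$ [BK, OPT].

Let $\alpha$ be the dual action of $G$. We have $\operatorname{Ad}u_\gamma=\alpha_{\rho(\gamma,\cdot)}$, and the characters $\rho(\gamma,\cdot)$ are dense in $H$. Hence $Z(A)=C^*(R)=C(X)$, and
$$T=\int_H\alpha_h\,dh:A\to C(X)$$
is a faithful centre-valued trace through which every trace factors. All fibres of $A$ over $X$ are isomorphic to $C^*(Q,\sigma)$, which is simple [Sl].

Set $D=A\otimes\mathcal K$. For our algebras, Morita equivalence means $D\cong D'$. We extend $T$ to $D$ by the usual trace on $\mathcal K$, and put $\tau_x=\operatorname{ev}_x\circ T$. The symbol $A_\omega$ denotes the norm ultrapower along a free ultrafilter.

**Lemma 2.1.** *Suppose $R$ is torsion-free. Then $G$ fixes the Murray–von Neumann class of every projection $p\in D$, and acts trivially on $K_1(A)$. The function $T(p)$ is a constant $\tau(p)$, and $p$ is full if it is nonzero.*

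*Proof.* The stabilizer of such a class is an open, hence closed, subgroup of $G$. It contains every $\rho(\gamma,\cdot)$, so it contains $H$. Since $G/H$ is connected, the stabilizer is $G$. Thus $T(p)$ is translation invariant. If $p\neq0$, then $p$ is nonzero in every fibre, and the fibres are simple. ∎

The next lemma is essentially due to Elliott and Li.

**Lemma 2.2.** *If $\Gamma$ is finitely generated and $R$ is torsion-free, there is a $C(X)$-linear isomorphism $D\cong C(X)\otimes B\otimes\mathcal K$, where $B$ is $\mathbb C$ or a simple noncommutative torus.*

*Proof.* Suppose $t\in\Gamma$ has prime order $\ell$. Rescale $u_t$ so that $u_t^\ell=1$. Since $t\notin R$, the spectral projections of $u_t$ are unitarily equivalent. So $f=\ell^{-1}\sum_{j=0}^{\ell-1}u_t^j$ is full.

The corner $fAf$ is the closed span of the $fu_\gamma$ with $\gamma\in t^\perp=\ker\rho(t,\cdot)$. Comparing canonical traces shows that it is a twisted group algebra of $t^\perp/\langle t\rangle$. This group has a smaller torsion subgroup. Its radical is still torsion-free, since the centre has not changed. By induction, $A$ is Morita equivalent to a noncommutative torus.

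By [EL, Theorem 3.1], every noncommutative torus is Morita equivalent to some $C(\mathbb T^k)\otimes B$ with $B$ as stated. The resulting stable isomorphism identifies the centres $C(X)$ and $C(\mathbb T^k)$ of the multiplier algebras. With this identification it is $C(X)$-linear. ∎

We next produce approximately central rotation algebras, adapting an idea of [BKR]. For a real number $\vartheta$, let $A_\vartheta$ be the rotation algebra.

**Lemma 2.3.** *Suppose $Q$ is infinite. Then $A$ is $\mathcal Z$-stable. For every irrational $\vartheta$ and every separable $S\subset A_\omega$, there is a unital homomorphism $A_\vartheta\to A_\omega\cap S'$.*

*Proof.* Let $\mathcal P$ be the class of separable unital C\*-algebras that map unitally into $A_\omega\cap S'$ for every separable $S$. By the usual reindexing argument, it suffices to test $S=A$. The class is closed under unital subalgebras and maximal tensor products. A diagonal argument shows that it is closed under closures of increasing unital unions of sequences.

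*Step 1: $\mathcal P$ contains $A_\varphi$ for some $\varphi\notin\mathbb Z$.* Let $U$ be an open neighbourhood of $1$ in $H$. The set $Q_U=\{q:\rho(q,\cdot)\in U\}$ has dense image in $U$. It is infinite because $H$ has no isolated points. By the Riemann–Lebesgue lemma, some $q'\in Q_U$ satisfies $|\int_Uh(q')\,dh|<|U|/2$. By density, $\operatorname{Re}\rho(q,q')<1/2$ for some $q\in Q_U$. Shrinking $U$ gives two central sequences of unitaries whose commutator in $A_\omega$ is a scalar $\mathbf e(\varphi)\ne1$.

*Step 2: $\mathcal P$ contains $M_a\oplus M_b$ for coprime $a,b$.* Choose integers $r,s$ with $ar-bs=1$. In any $K_0$-group,
$$[1]=a\,(r[1]-by)+b\,(ay-s[1]). \tag{1}$$
Both bracketed classes have positive trace when $y$ has trace in $(s/a,r/b)$.

If $\varphi$ is irrational, choose such a $y\in K_0(A_\varphi)$. Positivity and cancellation in $A_\varphi$ [R2] turn (1) into a unital embedding of $M_a\oplus M_b$.

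If $\varphi$ has denominator $q\geq2$, then $A_\varphi^{\otimes n}$ is the endomorphism algebra of a vector bundle of rank $q^n$ on $\mathbb T^{2n}$. Choose $y$ with trace within $q^{-n}$ of the midpoint of the interval. For large $n$, both bracketed classes have rank at least $2n$. In that range K-classes are represented by vector bundles, uniquely up to isomorphism. So (1) gives a unital embedding into $A_\varphi^{\otimes n}$.

*Step 3.* The case $M_2\oplus M_3$ shows that $A$ is approximately divisible, hence $\mathcal Z$-stable [TW]. By [PV], $A_\vartheta$ embeds unitally in $\varinjlim(M_{q_n}\oplus M_{q_{n-1}})$, where the $q_n$ are the continued fraction denominators of $\vartheta$. Consecutive denominators are coprime, so $A_\vartheta\in\mathcal P$. ∎

**From here to the end of Section 5, $R$ is torsion-free and $Q$ is infinite.**

**Corollary 2.4.** *Let $p\in D$ be a nonzero projection.*

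1. *If $a\in(pDp)_+$ and $q$ is a projection with $\tau(q)<\lim_n\tau_x(a^{1/n})$ for all $x$, then $q$ is equivalent to a projection in $\overline{aDa}$.*
2. *Projections with the same $K_0$-class are equivalent, and $U(pDp)/U_0(pDp)\to K_1(A)$ is bijective.*
3. *The group $\tau(K_0(A))$ is dense in $\mathbb R$, and every class of positive trace is the class of a projection.*

*Proof.* Nonzero corners of $D$ are full, nuclear and $\mathcal Z$-stable. Their Cuntz semigroups are almost unperforated [Rø, Theorem 4.5], and their quasitraces are traces [Ha]. In (1), $a$ is nonzero in every fibre, hence full. So (1) is strict comparison for a full element [Rø, Proposition 3.2].

Statement (2) is cancellation of full projections and $K_1$-bijectivity for unital $\mathcal Z$-stable algebras [Ji, Theorems 1 and 2].

Step 2 above gives nonzero projections of arbitrarily small trace. Together with (1), this proves (3). ∎

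The radical of a finitely generated subgroup of $\Gamma$ need not lie in $R$. The following lemma removes this difficulty.

**Lemma 2.5.** *Let $\Gamma_0\subset\Gamma$ be finitely generated. Put $R_0=R\cap\Gamma_0$, $X_0=\widehat{R_0}$ and $A_0=C^*(\Gamma_0,\sigma)$. There are a unital inclusion $A_0\subset A_1$ with $Z(A_1)=C(X_0)$, a homomorphism $\Psi:A_1\to A_\omega$ extending the inclusion of $A_0$, and a $C(X_0)$-linear isomorphism*
$$A_1\otimes\mathcal K\cong C(X_0)\otimes B\otimes\mathcal K,$$
*where $B$ is a simple infinite-dimensional noncommutative torus.*

*Proof.* Choose $\chi_1,\dots,\chi_m\in H$, with $m\geq1$, whose common kernel in $\Gamma_0$ is $R_0$. Approximating $\chi_k$ by characters $\rho(\gamma,\cdot)$ gives a unitary $w_k\in A_\omega$ that implements $\alpha_{\chi_k}$ on $A$. Each $w_k$ is represented by a sequence of generators $u_\gamma$, so the $w_k$ commute up to scalars.

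Choose an irrational $\vartheta$ such that $\mathbf e(b\vartheta)\notin\bigcup_k\chi_k(\Gamma)$ for all integers $b\neq0$. By Lemma 2.3 there are pairs of unitaries $v_k,v_k'\in A_\omega$ satisfying the relation of $A_\vartheta$, each pair commuting with $A$, with all $w_j$, and with the other pairs. Then
$$(\gamma,a,b)\longmapsto u_\gamma\prod_k(w_kv_k)^{a_k}\prod_k(v'_k)^{b_k}$$
is a projective representation of $\Gamma_1=\Gamma_0\oplus\mathbb Z^m\oplus\mathbb Z^m$. Let $A_1$ be the twisted group algebra of its cocycle, and let $\Psi$ be the induced homomorphism.

Suppose $(\gamma,a,b)$ lies in the radical of $\Gamma_1$. Commutation with the $v_k'$ gives $a=0$. Commutation with $w_kv_k$ then gives $\chi_k(\gamma)=\mathbf e(\pm b_k\vartheta)$. So $b=0$ and $\gamma\in R_0$. Conversely, $R_0$ lies in the radical.

Now apply Lemma 2.2. We have $B\neq\mathbb C$ because $\Gamma_1/R_0$ is infinite. ∎

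## 3. A canonical determinant

Let $V=C(X,\mathbb R)/\mathbb R1$, with the quotient norm. Since $T$ is constant on projections, the de la Harpe–Skandalis determinant [HS] gives a homomorphism
$$\Delta:U^0_\infty(A)\to V,\qquad \Delta\big(\mathbf e(h_1)\cdots\mathbf e(h_k)\big)=\sum_jT(h_j)$$
on the identity component of the stable unitary group. By this formula, $\Delta$ is invariant under conjugation by every unitary. Lemma 2.1 allows us to define, for every $u\in U_\infty(A)$,
$$\delta(u)=\int_G\Delta\big(u\,\alpha_g(u)^*\big)\,dg .$$

Conjugation invariance shows that $\delta$ is a homomorphism. It extends $\Delta$, because the $G$-average of $T(h)$ is constant. The integrand therefore equals $\delta(u)-\delta(\alpha_g(u))$, so
$$\int_G\delta(\alpha_g(u))\,dg=0. \tag{2}$$

For a unitary $u$ in a corner $pDp$, move $p$ into some $M_n(A)$ by a partial isometry and put $\delta(u)=\delta(u+1-p)$. This is independent of the choices, and it is additive under orthogonal sums. Taking a logarithm gives
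$$\|\delta(u)-\delta(v)\|\le\tau(p)\|u-v\|\qquad(u,v\in U(pDp),\ \|u-v\|<2). \tag{3}$$

The same construction for the commutative algebra $C^*(R)$ gives $\delta_X:U_\infty(C(X))\to V$. For $a\in M_n(C(X))$ and $b\in D$, write $a\otimes b=(a_{ij}b)\in M_n(D)$.

**Lemma 3.1.** *Let $v$ be a unitary and $f$ a projection in $M_n(C(X))$, and let $u\in U(pDp)$. Then*
$$\delta(v\otimes p)=\tau(p)\,\delta_X(v),\qquad\delta(f\otimes u)=\operatorname{rank}(f)\,\delta(u).$$

*Proof.* The homomorphism $v\mapsto\delta(v\otimes p)-\tau(p)\delta_X(v)$ vanishes on exponentials. It therefore factors through $K_1(C(X))$ and is constant on $G$-orbits. Since $\alpha_g(p)\sim p$, we have $\delta(\alpha_g(v)\otimes p)=\delta(\alpha_g(v\otimes p))$. By (2), the homomorphism has average zero on each orbit, so it vanishes.

The second formula is proved in the same way, using $\alpha_g(f)\sim f$ over $C(X)$. ∎

For $p\ne0$, define the *defect* of $u\in U(pDp)$ by
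$$\operatorname{def}(u)=\frac1{\tau(p)}\Big(\|\delta(u)\|+\sum_{l\ge1}2^{-l}\|T(u^l)\|\Big).$$
Call $u$ *standard* if its defect is zero. This means that $\delta(u)=0$ and that $u$ has Haar distribution for every tracial state of $pDp$.

The defect is invariant under conjugation by partial isometries. It is norm continuous, even when $p$ varies, because close projections are conjugate by a unitary close to $1$.

For $f\in C(X,\mathbb R)$ we have
$$\delta(\mathbf e(f)u)=\delta(u)+\tau(p)f,\qquad \|T((\mathbf e(f)u)^l)\|=\|T(u^l)\|. \tag{4}$$
Thus a central rotation removes the determinant without changing the rest of the defect.

## 4. Classification of standard unitaries

Write $u\sim_\varepsilon v$ if $\|wuw^*-v\|<\varepsilon$ for some unitary $w$. The first lemma is a familiar stable uniqueness argument; compare [Da].

**Lemma 4.1.** *Given $\varepsilon,\ell>0$, there is a diagonal scalar unitary matrix $d$ with the following property. If unitaries $u,v$ in a unital C\*-algebra are joined by a unitary path of length at most $\ell$, then $u\oplus d\sim_\varepsilon v\oplus d$.*

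*Proof.* Let $z$ generate $C(\mathbb T)$. The loop $z\oplus\bar z$ in $SU(2)$ can be perturbed to avoid $-1$. It then equals $e^{ih}$ with $\|h\|\le\pi$. Each ordered eigenvalue function of
$$h\oplus\operatorname{diag}(\pi j/N)_{|j|\le N}$$
varies by at most $2\pi/N$. A further small perturbation makes the eigenvalues distinct everywhere. The eigenprojections then define line bundles on the circle, which are trivial.

For large $N$ we thus obtain a matrix-valued unitary $s(z)$ and a diagonal scalar unitary $d_0$ with $z\oplus s(z)\sim_{\varepsilon/3}d_0$.

Fix $k>3\ell/\varepsilon$ and put $d=d_0^{\oplus k}$. Choose unitaries $u=y_0,\dots,y_k=v$ with $\|y_i-y_{i-1}\|<\varepsilon/3$. Then
$$u\oplus d\ \sim_{\varepsilon/3}\ y_0\oplus\bigoplus_{i=1}^k\big(y_i\oplus s(y_i)\big).$$
A permutation turns the right side into $v\oplus\bigoplus_i(y_{i-1}\oplus s(y_i))$, which is $\sim_{2\varepsilon/3}v\oplus d$. ∎

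The next lemma gives a length bound independent of $X$. Related bounds for homogeneous algebras are due to Phillips [P1]. We derive ours from comparison.

**Lemma 4.2.** *Let $y\in U(pDp)$ satisfy $[y]=0$ in $K_1$ and $\|\delta(y)\|\le\tau(p)$. Then $y\oplus1_8$ is joined to the identity of $M_9(pDp)$ by a unitary path of length at most $3\pi$.*

*Proof.* Put $P=pDp$ and $\varepsilon=1/16$. Rescale $T$ and $\delta$ so that $\tau(p)=1$.

*Step 1: a logarithm in a large matrix algebra.* Put $\varepsilon_1=\varepsilon/4$. By Corollary 2.4, $y$ is joined to $1$ by a rectifiable path. Lemma 4.1 gives a diagonal scalar unitary $d$ such that $y\oplus d$ is within $\varepsilon_1$ of a unitary with finite spectrum. Hence there is a unitary $W$ with
$$\|W-y\oplus d\|<\varepsilon_1,\qquad 1\notin\operatorname{sp}W .$$

Write $d=d_1\oplus d_2$, where $d_1$ consists of the $m$ entries within $2\varepsilon_1$ of $1$. Write $W$ in blocks according to $(y\oplus d_1)\oplus d_2$. Then $\|W_{12}\|,\|W_{21}\|<\varepsilon_1$ and $\|(1-W_{22})^{-1}\|\le1/\varepsilon_1$. Put
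$$W'=W_{11}+W_{12}(1-W_{22})^{-1}W_{21}.$$

In a faithful representation, if $\eta=(1-W_{22})^{-1}W_{21}\xi$, then $W(\xi,\eta)=(W'\xi,\eta)$. So $W'$ is an isometry, and the same argument for $W^*$ shows that it is unitary. Also, $1-W'$ is a Schur complement of $1-W$, so it is invertible.

Thus $W'=\mathbf e(a)$ for some $a\in M=M_{m+1}(P)$ with $0\le a\le1$. Putting $Y=y\oplus1_m$, we have
$$\|Y-\mathbf e(a)\|<4\varepsilon_1=\varepsilon .$$

*Step 2: a logarithm of bounded support.* Identify $p$ with $1\oplus0_m\in M$. For $x\in X$, work in the finite von Neumann algebra generated by $M$ in the representation of $\tau_x$. Let $\mu_x$ be the spectral measure of $a$, of total mass $m+1$.

We have $(Y-1)(1-p)=0$, whereas $|\mathbf e(t)-1|\geq\varepsilon$ on $I=[\varepsilon,1-\varepsilon]$. So $1_I(a)\wedge(1-p)=0$, and
$$\mu_x(I)\le1 .$$

Let $g$ be $0$ on $[0,\varepsilon]$, $1$ on $[1-\varepsilon,1]$, and linear in between. Put $b=g(a)$. Then $\|Y-\mathbf e(b)\|<(1+2\pi)\varepsilon<1/2$. Hence $Y\mathbf e(-b)=\mathbf e(k)$ for a self-adjoint $k$ with $\|k\|\le1/8$.

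The support of $k$ lies under $p\vee1_I(a)$, which has trace at most $2$. So $\|T(k)\|\le1$. Since $\delta(y)=T(k)+T(b)$ in $V$, there is a constant $c$ with $\|T(b)-c\|\le2$. For every $x$ it follows that
$$\mu_x((1-\varepsilon,1])\ge c-3,\qquad\mu_x([0,\varepsilon))\ge(m+1-c)-3 .$$

By Corollary 2.4, the hereditary subalgebras generated by $(a-1+\varepsilon)_+$ and $(\varepsilon-a)_+$ contain projections $p_1$ and $p_0$, possibly zero, with
$$\tau(p_1)>c-4,\qquad\tau(p_0)>(m+1-c)-4 .$$
We have $bp_1=p_1$ and $bp_0=0$. So $f=1-p_0-p_1$ commutes with $b$, satisfies $\mathbf e(b)=\mathbf e(fb)$, and has $\tau(f)<8$.

*Step 3: removing the extra rows.* Put $s=Y-1\in pMp$ and $t=\mathbf e(b)-1\in fMf$. Then $\|s-t\|<1/2$. The matrix
$$J=\begin{pmatrix}(p-pfp)^{1/2}&-pf\\ fp&(f-fpf)^{1/2}\end{pmatrix}$$
is a unitary in the corner of $M_2(M)$ given by $p\oplus f$. We have
$$\|(p-pfp)^{1/2}s\|=\|(1-f)s\|=\|(1-f)(s-t)\|<\tfrac12,$$
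and likewise for $s^*$. Hence all four entries of $J(s\oplus0)J^*-(0\oplus t)$ have norm less than $1/2$.

Therefore $y\oplus f\sim_1\mathbf e(0\oplus fb)$ in this corner. So $y\oplus f$ is joined to the identity by a path of length at most $\pi/3+2\pi$. Finally, $f\precsim1_8$ by comparison. ∎

**Proposition 4.3.** *For every $\varepsilon>0$ there is $\nu>0$, independent of $p$, such that any $u,v\in U(pDp)$ with the same $K_1$-class and with defects less than $\nu$ satisfy $u\sim_\varepsilon v$.*

*Proof.* Normalize $\tau(p)=1$ and assume $\varepsilon<1$. We prove $u\sim_{7\varepsilon}v$.

By Lemmas 4.1 and 4.2, there is a diagonal scalar unitary $d$, of some size $N$ and depending only on $\varepsilon$, with the following property. For unitaries $u_0,v_0$ in any nonzero corner $p_0Dp_0$,
$$[u_0]=[v_0]\ \text{ and }\ \|\delta(u_0)-\delta(v_0)\|\le\tau(p_0)\quad\Longrightarrow\quad u_0\oplus(d\otimes p_0)\sim_{3\varepsilon}v_0\oplus(d\otimes p_0). \tag{5}$$
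The tolerance $3\varepsilon$ lets us assume that the entries of $d$ are $m$-th roots of unity, where $2\pi/m<\varepsilon$.

Choose the remaining constants in this order.

- Take $c>0$ with $2cN<(1-2c)/m$.
- Take a multiple $n$ of $m$ with $4\pi/n<\min(\varepsilon,c/4)$. Let $I_j$ be the open arc of length $2\pi/n$ centred at $\mathbf e(j/n)$, for $1\le j\le n$.
- Take $\nu<c/4$ so small that every probability measure $\mu$ on $\mathbb T$ with $\sum_l2^{-l}|\int z^l\,d\mu|<\nu$ satisfies $\mu(I_j)>(1-c)/n$ for all $j$.

Fix a projection $q$ with $(1-2c)/n<\tau(q)<(1-c)/n$. Let $f_j\geq0$ be a continuous function with open support $I_j$. By comparison there are projections $q_j\sim q$ in the mutually orthogonal algebras $\overline{f_j(u)Df_j(u)}$. Put
$$f=\sum_jq_j,\qquad p_0=p-f,\qquad b=\sum_j\mathbf e(j/n)q_j .$$
Then $c<\tau(p_0)<2c$.

Orthogonality gives $\|uf-b\|\le\pi/n$ and $\|fu-b\|\le\pi/n$. So $\|u-(p_0up_0+b)\|\le2\pi/n$. Polar decomposition gives $u_0\in U(p_0Dp_0)$ with
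$$\|u-(u_0+b)\|\le4\pi/n .$$

Do the same for $v$. By cancellation, after conjugating $v$ we may assume that the projections $q_j$ and $p_0$ are the same for both. Then $[u_0]=[v_0]$, and (3) gives
$$\|\delta(u_0)-\delta(v_0)\|\le2\nu+8\pi/n<c<\tau(p_0).$$
So (5) applies.

Group the $q_j$ into $m$ consecutive blocks. This puts $b$ within $\varepsilon$ of $b'=\sum_{l=1}^m\mathbf e(l/m)Q_l$, where each block sum satisfies
$$\tau(Q_l)>(1-2c)/m>N\tau(p_0).$$
By comparison, $b'$ has a direct summand equivalent to $d\otimes p_0$. Hence $u_0+b'\sim_{3\varepsilon}v_0+b'$, and so $u\sim_{7\varepsilon}v$. ∎

**Corollary 4.4.** *Every class in $K_1(A)$ is represented by a standard unitary in every nonzero corner $pDp$. With $\varepsilon,\nu$ as above, every unitary of defect less than $\nu$ is within $\varepsilon$ of a standard unitary in the same corner.*

*Proof.* Write $p=p_0+q_1+\dots+q_n$, with the $q_j$ equivalent and $0<\tau(p_0)<\tau(p)/n$. Represent the given class by $y\in U(p_0Dp_0)$, and put $u_n=y+\sum_j\mathbf e(j/n)q_j$. Then $\|T(u_n^l)\|\le\tau(p)/n$ for $1\le l<n$.

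After a central rotation (4), we have $\operatorname{def}(u_n)\to0$. By Proposition 4.3, suitable conjugates of a subsequence form a Cauchy sequence. Its limit is standard and has the given class. The second assertion follows from the first and Proposition 4.3. ∎

## 5. Circle algebras over the centre

A *circle algebra* is a finite direct sum $C=\bigoplus_sM_{n_s}(C(\mathbb T))$. Let $p_s$ be the first diagonal matrix unit of the $s$-th summand, and let $z_s$ be the canonical unitary of $p_sCp_s$. The classes $[p_s]$ and $[z_s]$ form a basis of $K_*(C)$. Circle algebras are semiprojective [Lo]. In particular, their homomorphisms into sequence algebras and ultrapowers lift to sequences of homomorphisms.

Call a homomorphism $\eta:C\to D$ *standard* if every $\eta(z_s)$ is a standard unitary in a nonzero corner. For any homomorphism $\eta$, define
$$\eta^X:C(X)\otimes C\to D,\qquad f\otimes c\mapsto f\eta(c).$$
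If $\eta$ is standard, then $T\circ\eta^X=\mathrm{id}\otimes t$, where $t$ is the Haar trace on $C$ with $t(p_s)=\tau(\eta(p_s))$. In particular, $\eta^X$ is injective.

**Lemma 5.1.**

1. *Every graded homomorphism $K_*(C)\to K_*(D)$ that sends each $[p_s]$ to a class of positive trace is induced by a standard homomorphism.*
2. *Let $\eta$ be standard. Let $\eta_k:C\to D$ satisfy $(\eta_k)_*=\eta_*$ and $\operatorname{def}(\eta_k(z_s))\to0$ for all $s$. Then $\operatorname{Ad}w_k\circ\eta_k\to\eta$ pointwise, for some unitaries $w_k$ in the unitization of $D$.*

*Proof.* For (1), Corollary 2.4 and stability of $D$ provide the matrix units, and Corollary 4.4 provides the images of the $z_s$. For (2), cancellation and stability let us conjugate $\eta_k$ so that it agrees with $\eta$ on matrix units. Then apply Proposition 4.3 in each corner $\eta(p_s)D\eta(p_s)$. ∎

**Lemma 5.2.** *Let $B$ be a simple infinite-dimensional noncommutative torus. Every finite subset of $B\otimes\mathcal K$ can be approximated arbitrarily well from the range of a standard homomorphism.*

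*Proof.* Here $X$ is a point and $\delta=0$. The algebra $B$ is an inductive limit of circle algebras [P2] and has real rank zero [BKR]. It therefore suffices to treat one unitary $u$ in a corner $P$ of $B\otimes\mathcal K$. We must approximate $u$ from an algebra $\bigoplus_jC^*(v_j)$, where the $v_j$ are standard and their supports sum to $1_P$.

If $\operatorname{sp}u\ne\mathbb T$, approximate $u$ by a unitary with finite spectrum. Then choose a standard unitary under each spectral projection.

If $\operatorname{sp}u=\mathbb T$, the distribution $\mu$ of $u$ has full support. Its quantile function gives a continuous degree-one map $g:\mathbb T\to\mathbb T$ carrying Haar measure to $\mu$. Choose a standard $v\in U(P)$ with $[v]=[u]$. Then $u$ and $g(v)$ define embeddings of $C(\mathbb T)$ that agree on K-theory and on the trace.

These embeddings are approximately unitarily equivalent by [CGSTW, Theorem B]. Indeed, $P$ is unital, simple, nuclear and $\mathcal Z$-stable. The other invariants in that theorem carry no extra information here: $K_*(C(\mathbb T))$ is free, and $\overline K_1^{\rm alg}(P)=K_1(P)$ because the unique trace has dense range on $K_0$. So $u$ is approximated from $C^*(wvw^*)$ for suitable unitaries $w$. ∎

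**Theorem 5.3.** *Every finite subset of $D$ can be approximated arbitrarily well from the range of $\eta^X$, for some standard homomorphism $\eta$.*

*Proof.* Fix a finite set $F$ and $\varepsilon>0$. We may assume $F\subset A_0\otimes\mathcal K$, with $A_0$ as in Lemma 2.5. That lemma gives a $C(X_0)$-linear homomorphism
$$\Psi:A_1\otimes\mathcal K=C(X_0)\otimes B\otimes\mathcal K\to D_\omega$$
that fixes $F$. By Lemma 5.2, choose a circle algebra $C\subset B\otimes\mathcal K$ with standard inclusion, and elements $c_a\in C(X_0)\otimes C$ with $\|c_a-a\|<\varepsilon$ for $a\in F$.

Lift $\Psi|_{1\otimes C}$ to homomorphisms $\psi_k:C\to D$. By $C(X_0)$-linearity,
$$\lim_\omega\|\psi_k^X(c_a)-a\|<\varepsilon .$$

Each $1\otimes p_s$ is full, so $\psi_k(p_s)\neq0$ for $\omega$-almost all $k$. For any points $x_k\in X$, the normalized traces $\tau_{x_k}/\tau(\psi_k(p_s))$ define a tracial state on the corner of $D_\omega$ given by $\Psi(1\otimes p_s)$. Its pullback to $p_s(B\otimes\mathcal K)p_s$ is the unique tracial state there, for which $z_s$ has Haar distribution. Since the $x_k$ are arbitrary,
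$$\lim_\omega\frac{\|T(\psi_k(z_s)^l)\|}{\tau(\psi_k(p_s))}=0\qquad(l\geq1).$$
Pass to a subsequence along which all these limits are ordinary limits.

By (4), there are $f_{k,s}\in C(X,\mathbb R)$ such that the defect of $\mathbf e(-f_{k,s})\psi_k(z_s)$ tends to zero. Corollary 4.4 gives standard unitaries $y_{k,s}$ in the same corners with
$$\|\mathbf e(f_{k,s})y_{k,s}-\psi_k(z_s)\|\to0 .$$

Define $\eta_k$ and $\psi_k'$ to agree with $\psi_k$ on matrix units, with
$$\eta_k(z_s)=y_{k,s},\qquad\psi'_k(z_s)=\mathbf e(f_{k,s})y_{k,s}.$$
Then $\eta_k$ is standard, and $\eta_k^X$ and $(\psi_k')^X$ have the same range. Since $\psi_k'-\psi_k\to0$ pointwise, this range contains $F$ to within $\varepsilon$ for large $k$. ∎

**Theorem 5.4.** *Let $A,A'$ have the same torsion-free radical $R$, with $Q,Q'$ infinite. Let $\kappa:K_*(A)\to K_*(A')$ be an isomorphism of graded $K_*(C(X))$-modules with $\tau'\circ\kappa=\lambda\tau$ for some $\lambda>0$. Then $\kappa$ is induced by a $C(X)$-linear isomorphism $D\to D'$. If $\kappa[1]=[1]$, then $A\cong A'$.*

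*Proof.* Divide $T'$, $\tau'$ and $\delta'$ by $\lambda$. This changes neither the defects nor the formulas of Lemma 3.1.

By a *partial isomorphism* we mean a map
$$\phi=(\eta')^X\circ(\eta^X)^{-1}:E\to E',$$
where $\eta:C\to D$ and $\eta':C\to D'$ are standard, $\eta'_*=\kappa\eta_*$, and $E,E'$ are the ranges of $\eta^X$ and $(\eta')^X$. By Lemma 5.1, every standard $\eta$ occurs in a partial isomorphism. So does every standard $\eta'$.

*Step 1: partial isomorphisms are compatible with $\kappa$ and preserve defects.* By the Künneth formula, $K_*(E)=K_*(C(X))\otimes K_*(C)$. Since $\kappa$ is a module map, it agrees with $\phi_*$ on classes coming from $E$.

The formula for $T\circ\eta^X$ gives $T'\phi=T$. Therefore $\delta'\phi-\delta$ vanishes on exponentials and factors through $K_1(E)$. That group is generated by the classes of $v\otimes\eta(p_s)$ and $f\otimes\eta(z_s)$, with $v$ a unitary and $f$ a projection over $C(X)$. By Lemma 3.1, $\delta'\phi-\delta$ vanishes on these classes. So $\delta'\phi=\delta$.

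*Step 2: approximate extension.* Fix a partial isomorphism $\phi$, given by $\eta,\eta'$. By Theorem 5.3 there are partial isomorphisms $\phi_k:E_k\to E_k'$ with $\operatorname{dist}(a,E_k)\to0$ for every $a\in D$. By semiprojectivity there are homomorphisms $j_k:C\to E_k$ converging pointwise to $\eta$.

By Step 1, $(\phi_kj_k)_*=\eta'_*$ for large $k$, and
$$\operatorname{def}(\phi_kj_k(z_s))=\operatorname{def}(j_k(z_s))\to0 .$$
By Lemma 5.1, after conjugating $\phi_k$ we may assume $\phi_kj_k\to\eta'$. By $C(X)$-linearity,
$$\big(j_k^X(c),\ \phi_kj_k^X(c)\big)\longrightarrow\big(\eta^X(c),\ \phi\eta^X(c)\big)\qquad(c\in C(X)\otimes C).$$
Thus the graphs of the $\phi_k$ asymptotically contain the graph of $\phi$, while their domains asymptotically contain $D$. The same holds with $D$ and $D'$ interchanged.

*Step 3: the limit.* Fix dense sequences in $D$ and $D'$. Using Step 2 alternately on the two sides, choose graphs $\mathcal G_n\subset D\oplus D'$ of partial isomorphisms and finite sets $F_n\subset\mathcal G_n$ such that:

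- each element of $F_n$ is within $2^{-n}$ of $F_{n+1}$;
- for even $n$, the first $n$ terms of the sequence in $D$ are within $2^{-n}$ of first coordinates of elements of $F_n$;
- for odd $n$, the same holds for $D'$ and second coordinates.

Put
$$\mathcal G=\{\xi\in D\oplus D':\operatorname{dist}(\xi,\mathcal G_n)\to0\}.$$
This is a C\*-subalgebra and a $C(X)$-submodule. Both coordinate projections are isometric on $\mathcal G$, because they are isometric on each $\mathcal G_n$. Every element of $F_n$ is within $2^{1-n}$ of $\mathcal G$, so both projections are onto.

Hence $\mathcal G$ is the graph of a $C(X)$-linear isomorphism $\Phi:D\to D'$. Projections in $\mathcal G$, and unitaries in its unitization, are close to ones from $\mathcal G_n$ for large $n$. So $\Phi_*=\kappa$ by Step 1.

If $\kappa[1]=[1]$, cancellation gives $\Phi(1\otimes e_{11})\sim1\otimes e_{11}$. Hence $A\cong A'$. ∎

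## 6. Proofs of Theorems A and B

We now allow $Q$ to be finite. For torsion-free $R$, recall that $U(C(X))/U_0(C(X))=R$ and that $K_*(C(X))=\Lambda R$ as a ring. Every isomorphism $h:C(X)\to C(X')$ therefore induces $\Lambda g$ for some group isomorphism $g:R\to R'$.

**Proposition 6.1.** *Suppose $R,R'$ are torsion-free. Let $g:R\to R'$ be an isomorphism. Let $\kappa:K_*(A)\to K_*(A')$ be a graded isomorphism, semilinear over $\Lambda g$, with $\tau'\kappa=\lambda\tau$ for some $\lambda>0$. Then $A$ and $A'$ are Morita equivalent. If $\kappa[1]=[1]$, they are isomorphic.*

*Proof.* Identify $R$ with $R'$ through $g$. If $Q$ and $Q'$ are infinite, apply Theorem 5.4.

Suppose $Q$ is finite, so that the fibres are matrix algebras $M_q$. Take a finitely generated $\Gamma_0$ mapping onto $Q$. Its radical is $R_0=R\cap\Gamma_0$, and $A$ is the pullback of $A_0=C^*(\Gamma_0,\sigma)$ along $X\to X_0=\widehat{R_0}$.

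By Lemma 2.2, $A=\operatorname{End}(\mathcal E)$ for a rank-$q$ vector bundle $\mathcal E$ pulled back from the torus $X_0$. Thus
$$K_*(A)=K^*(X),\qquad[1]=[\mathcal E],\qquad\tau=\operatorname{rank}/q .$$
The trace range is cyclic, so $Q'$ is also finite, by Corollary 2.4. Both algebras are then Morita equivalent to $C(X)$.

Now suppose $\kappa[1]=[1]$. The map $\kappa$ is multiplication by a unit of rank one in $K^0(X)$. Hence $q=q'$ and $c_1(\mathcal E)\equiv c_1(\mathcal E')\pmod q$. By continuity of Čech cohomology, we can enlarge $R_0$ so that both bundles come from $X_0$ and the congruence holds there.

The algebra $A_0$ consists of the $H$-equivariant functions $\widehat{\Gamma_0}\to M_q$, and $\widehat{\Gamma_0}\to X_0$ is a finite covering. So both matrix bundles are flat. Flat matrix bundles over a torus are classified by their obstruction class in $H^2(X_0,\mathbb Z/q)$ [Ch], which here is $c_1\bmod q$. This proves $A\cong A'$.

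For completeness, we recall the reason for the last fact. The holonomy is a $q$-dimensional projective representation of the lattice $\pi_1(X_0)$, and the obstruction class is its commutator bicharacter. Two representations with the same bicharacter can be normalized to have the same cocycle. They are then sums of twists, by characters, of one irreducible representation. The character group is connected, so the holonomies are homotopic and the bundles are isomorphic. ∎

For torsion-free $R$, a class $x\in K_0(A)$ has $\tau(x)>0$ exactly when some positive multiple of $x$ is the class of a nonzero projection. For infinite $Q$ this follows from Corollary 2.4. For finite $Q$ it follows from the stable range of vector bundles on tori. Consequently:

$$\text{every order isomorphism }K_0(A)\to K_0(A')\text{ multiplies the trace by a positive constant.} \tag{6}$$

**Proof of Theorem A.** A stable isomorphism induces an isomorphism of the centres of the multiplier algebras. This gives necessity. For torsion-free radicals, sufficiency follows from (6) and Proposition 6.1.

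In general, let $R_t$ be the torsion subgroup of $R$. Put $Y=\widehat{R_t}$ and $A^0=C^*(\Gamma/R_t,\sigma)$. The radical of $\Gamma/R_t$ is the torsion-free group $R/R_t$.

The open surjection $G\to Y$ of compact metric spaces has a continuous section $s$, since $Y$ is zero-dimensional. Let $\pi:A\to A^0$ be the quotient map. The homomorphism
$$A\to C(Y,A^0),\qquad a\mapsto\big(y\mapsto\pi\alpha_{s(y)}(a)\big),$$
is $C(Y)$-linear and is an isomorphism on each fibre. So it is an isomorphism.

Given $(h,\kappa)$, the map $h$ induces a homeomorphism $Y\cong Y'$ between the spaces of components of $X$ and $X'$. Fix $y\in Y$. The group $K_*(A^0)$ is the quotient of $K_*(A)$ by the classes $[f]\cdot x$, where $f$ is a central projection vanishing at $y$. Its positive cone, unit and module structure are the induced ones.

Hence $(h,\kappa)$ descends to an isomorphism of the invariants of $A^0$ and $A'^0$. Apply the torsion-free case and tensor with $C(Y)$. ∎

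**Proof of Theorem B.** By Proposition 6.1 and (6), it suffices to identify $K_*(A)$ with $L$, together with the unit, the trace and the module structure.

First let $\Gamma$ be finitely generated, and let $\theta$ be a real lift of $\rho$. We use Elliott's computation [E1]. The deformation $t\theta$ gives an isomorphism
$$\mu_\theta:\Lambda\Gamma=K_*(C^*(\Gamma))\to K_*(A_\theta).$$
It is natural for homomorphisms that preserve the real forms, and it is compatible with external products. With the appropriate sign for the Bott element, it satisfies
$$\tau(\mu_\theta x)=(\exp(\iota_\theta)x)_0 .$$

The Chern character $\operatorname{ch}=\exp(\iota_\theta)\mu_\theta^{-1}:K_*(A)\to L$ does not depend on the lift [E1]. This can also be read off from the trace formula. For an integral form $N$, the map $\mu_{\theta+N}^{-1}\mu_\theta$ is independent of $\theta$, by continuity. For generic $\theta$ the trace is injective on $K_0$, which forces this map to be $\exp(-\iota_N)$ in even degree. Tensoring with $C(\mathbb T)$ gives the odd case.

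It follows that $\operatorname{ch}$ is natural for all homomorphisms preserving $\rho$, and is compatible with external products. Apply this to the addition map $R\oplus\Gamma\to\Gamma$, which induces the multiplication $Z(A)\otimes A\to A$. We get
$$\operatorname{ch}([u_r]\cdot x)=r\wedge\operatorname{ch}(x).$$
Also $\operatorname{ch}[1]=1$ and $\tau(x)=\operatorname{ch}(x)_0$.

The general case follows by taking the direct limit over finitely generated subgroups. ∎

## 7. Opposite algebras

Let $\Gamma=\mathbb Z^n$, and let $\overline R=\Gamma\cap\mathbb QR$ be the saturation of the radical. Note that $A_\theta^{\rm op}\cong A_{-\theta}$.

**Lemma 7.1.** *If $A_\theta\cong A_{\theta'}$, there is an isomorphism $g:\overline R\to\overline{R'}$ with $gR=R'$ and*
$$\theta'(gx,gy)\equiv\theta(x,y)\pmod{\mathbb Z}\qquad(x,y\in\overline R).$$

*Proof.* Take $g,\kappa$ as in Theorem B with $\kappa(1)=1$, and extend $g$ rationally. Then $\kappa=\Lambda g$ on $\Lambda R$. Since $L'$ is torsion-free, the same holds on $L\cap\Lambda_{\mathbb Q}(\mathbb QR)$.

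The top-degree component of any element of $L'$ lies in $\Lambda\Gamma'$. So $g\overline R\subset\Gamma'$, and by symmetry $g\overline R=\overline{R'}$.

For $x,y\in\overline R$, the number $\theta(x,y)$ is rational, and $x\wedge y+\theta(x,y)\in L$. Its image $gx\wedge gy+\theta(x,y)$ lies in $L'$. So does $gx\wedge gy+\theta'(gx,gy)$. The difference is a scalar in $L'$, hence an integer. ∎

**Proof of Theorem C.** *The example.* Let $x\in R$. Pairing with $e_4$ and $e_5$ gives $x_4=x_5=0$, $81\mid x_2$ and $729\mid x_3$. Pairing with $e_3$ then gives $9\mid x_1$. These conditions are also sufficient, so
$$R=9\mathbb Z\oplus81\mathbb Z\oplus729\mathbb Z\ \subset\ \overline R=\mathbb Z^3 .$$

Suppose $A_\theta\cong A_{-\theta}$. Take $g$ from Lemma 7.1 and write $ge_j=\sum_ig_{ij}e_i$. Since $gR=R$,
$$9\mid g_{21},\qquad9\mid g_{32},\qquad81\mid g_{31}.$$
Expanding $\theta(ge_i,ge_j)$ with these divisibilities gives the following congruences of integers modulo $3$:
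$$3\,\theta(ge_1,ge_2)\equiv g_{11}g_{22},\qquad 9\,\theta(ge_1,ge_3)\equiv g_{11}g_{33},\qquad 27\,\theta(ge_2,ge_3)\equiv g_{22}g_{33}.$$
By Lemma 7.1, each left side is congruent to $-1$. Multiplying gives
$$(g_{11}g_{22}g_{33})^2\equiv-1\pmod3,$$
which is impossible.

*Dimension at most four.* If $\operatorname{rank}R\geq n-1$, then $\theta$ is rational. By the normal form for integral alternating forms, $\theta$ is a direct sum of $2\times2$ blocks and a zero block in some basis of $\mathbb Z^n$. Negating one basis vector in each $2\times2$ block carries $\theta$ to $-\theta$.

For $n\le4$, it remains to treat $\operatorname{rank}R\le2$. We do this for every $n$. By Lemma 2.2 and the Künneth formula, $L$ is a free graded $\Lambda R$-module. Write $L=\Lambda R\otimes W$ with $W=W_{\rm even}\oplus W_{\rm odd}$.

Suppose $R$ has basis $r_1,r_2$, and write
$$1=w_0+r_1\wedge w_1+r_2\wedge w_2+r_1\wedge r_2\wedge w_{12},$$
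where $w_0,w_{12}\in W_{\rm even}$ and $w_1,w_2\in W_{\rm odd}$. By Smith normal form, we may choose the bases of $R$ and $W_{\rm odd}$ so that $w_1,w_2$, when nonzero, are multiples of distinct basis vectors. Hence $W$ has a graded automorphism $f$ that fixes $W_{\rm even}$ pointwise and satisfies $fw_1=-w_1$ and $fw_2=w_2$.

Let $x\mapsto x^\dagger$ be the anti-automorphism of the exterior algebra that fixes degree one. It anticommutes with $\iota_\theta$. So it maps $L$ onto the lattice $L'$ of $-\theta$, and $L'=\Lambda R\otimes W^\dagger$. Define
$$gr_1=r_1,\qquad gr_2=-r_2,\qquad\kappa(a\wedge w)=(\Lambda g)(a)\wedge(fw)^\dagger .$$
Then $\kappa:L\to L'$ is a parity-preserving semilinear isomorphism that preserves degree-zero components. Moreover,
$$\kappa(1)=w_0^\dagger-r_1\wedge w_1^\dagger-r_2\wedge w_2^\dagger-r_1\wedge r_2\wedge w_{12}^\dagger=1^\dagger=1 .$$
Theorem B gives $A_\theta\cong A_{-\theta}$. If $\operatorname{rank}R<2$, the same argument applies with the missing terms omitted. ∎
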